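\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath,enumerate}
\usepackage[mathscr]{euscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\I}{\mathscr{I}}
\newcommand{\R}{\mathscr{R}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
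\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Branching multiplicities for compact open subgroups]{Branching multiplicities for arbitrary compact open subgroups of a $p$-adic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An irreducible representation of a reductive $p$-adic group contains each irreducible representation $\sigma$ of a compact open subgroup $H$ finitely many times. We bound this multiplicity, for all $H$ and $\sigma$ at once, by a power of $\dim\sigma/\vol(H)$ and determine the optimal exponent. For a simple group it is the Gelfand--Kirillov dimension of the representation divided by the dimension of the group, and it is always less than $1/2$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with how large the multiplicities in a branching rule for a $p$-adic group $G$ can be. For $G=\GL(3,F)$, with maximal compact subgroup $K$, Campbell and Nevins \cite{cn} studied the unramified principal series through the permutation representations $\Ind_H^K1$ of a family of open subgroups $H$, for which the intertwining numbers count double cosets. Onn and Singla \cite{os} went on to find the irreducible constituents. In general rank the double cosets already contain a wild classification problem \cite{opv}, so one asks instead how quickly these numbers can grow (see also \cite{kk}).

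For principal congruence subgroups the answer has long been known. If $G$ is simple and $\pi$ is irreducible, then the character expansion of Howe \cite{howe} and Harish-Chandra \cite{hc} shows that $\dim\pi^H$ grows like $[K:H]^{\theta(\pi)}$, where $\theta(\pi)$ is the Gelfand--Kirillov dimension of $\pi$ divided by $\dim G$. Marshall and Shin \cite{ms} gave a bound for these subgroups of $\GL(n)$ which is uniform in $\pi$. Much less is known for other subgroups. Estimates valid for all open subgroups arise in the limit multiplicity problem, where Finis and Lapid \cite{fl} obtained them with an unspecified power saving. The best explicit results we know of come from the work of Glazer, Gordon and Hendel \cite{ggh} on the integrability of characters. For the unramified principal series of $\GL(n)$ they bound the multiplicity of an irreducible representation $\rho$ of $K$ by $C(\dim\rho)^{(n-2)/(n+2)+\eps}$, and H\"older's inequality applied to their result bounds $\dim\pi^H$ by $C[K:H]^{n/(n+2)+\eps}$. Both exponents tend to the trivial value $1$ as the rank increases.

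We show that the principal congruence subgroups are extremal among all compact open subgroups. More precisely, let $G$ be any connected reductive group over a finite extension of $\Q_p$ and let $\pi$ be a representation of finite length. We prove in Theorem~\ref{thm:main} that
\begin{equation*}
\dim\Hom_H(\sigma,\pi)\leq C(\pi,\eps)\left(\frac{\dim\sigma}{\vol(H)}\right)^{\theta(\pi)+\eps}
\end{equation*}
for every compact open subgroup $H$ and every irreducible representation $\sigma$ of $H$. Here $\theta(\pi)<1/2$ is read off from the character expansion, and it cannot be replaced by a smaller number. There is no restriction on $p$ or on the depth of $\pi$. For the principal series of $\GL(n)$ the exponent is $n/(2n+2)$.

The character expansion turns the problem into that of bounding the measure of the part of a nilpotent orbit which lies in a translate of an arbitrary lattice. Over $\C$ the lattice becomes an ellipsoid, and a theorem of Berndtsson \cite{be1} implies that the logarithm of the measure is a concave function along geodesics in the space of ellipsoids. It is therefore bounded by its tangent at the round ball, which can be computed by Schur's lemma. Berndtsson's theorems have been used in a similar way for K\"ahler--Einstein metrics \cite{be2} and for Santal\'o's inequality \cite{ce}. We return to $\Q_p$ by resolution of singularities, applied to a high moment of the measure so as to obtain a bound for each individual lattice; the comparison of $p$-adic volumes with complex singularities is familiar from \cite{aa,ggh}. The last section applies the theorem to principal series representations, and gives a weaker bound which also holds in positive characteristic.

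\section{Admissible representations}\label{sec:adm}

Let $F$ be a finite extension of $\Q_p$ and let $\mathbb{G}$ be a connected reductive group over $F$ which is not a torus. Write $G=\mathbb{G}(F)$ and fix a Haar measure $\vol$ on $G$. The Lie algebra of $G$ decomposes as $\g=\z\oplus\bigoplus_i\g_i$, where $\z$ is the centre and the $\g_i$ are simple ideals. Nilpotent elements are understood to lie in $[\g,\g]$. A \emph{lattice} in $\g$ is a compact open $\Z_p$-submodule.

Fix a character $\psi$ of $\Q_p$ with kernel $\Z_p$ and a non-degenerate, symmetric, $G$-invariant, $\Q_p$-valued bilinear form $\langle\ ,\ \rangle$ on $\g$. For a lattice $L$ and a locally constant function $f$ of compact support we set
\begin{equation*}
L^\perp=\{Y\in\g:\langle Y,L\rangle\subseteq\Z_p\},\qquad
\hat f(Y)=\int_\g f(X)\psi(\langle Y,X\rangle)\,dX,
\end{equation*}
where $dX$ corresponds to $\vol$ under the exponential map near $0$.

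There are finitely many nilpotent $G$-orbits $\cO$ in $\g$, and each carries an invariant measure $\mu_\cO$ which is finite on compact subsets of $\g$ \cite{rao}. Let $\pi$ be a smooth complex representation of $G$ of finite length. By \cite[Theorem 16.2]{hc} there are constants $c_\cO=c_\cO(\pi)$ such that
\begin{equation}\label{eq:lce}
\tr\pi(f\circ\log)=\sum_\cO c_\cO\,\mu_\cO(\hat f)
\end{equation}
for all $f$ supported in a sufficiently small neighbourhood of $0$.

\begin{definition}
If $\cO$ is the orbit of a nilpotent element $X=\sum_iX_i$, with $X_i\in\g_i$, let
\begin{equation*}
\theta(\cO)=\max_i\frac{\dim[\g_i,X_i]}{2\dim\g_i}.
\end{equation*}
For non-zero $\pi$, let $\theta(\pi)$ be the maximum of $\theta(\cO)$ over the orbits with $c_\cO\neq0$.
\end{definition}

Note that $\theta(\pi)<1/2$. The Gelfand--Kirillov dimension of $\pi$ is half the largest dimension of an orbit with $c_\cO\neq0$. Thus, when $[\g,\g]$ is simple, $\theta(\pi)$ is the Gelfand--Kirillov dimension divided by $\dim[\g,\g]$.

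\begin{theorem}\label{thm:main}
Let $\pi$ be a non-zero smooth representation of $G$ of finite length.
\begin{enumerate}[(i)]
\item For each $\eps>0$ there is a constant $C$ such that
\begin{equation*}
\dim\Hom_H(\sigma,\pi)\leq C\left(\frac{\dim\sigma}{\vol(H)}\right)^{\theta(\pi)+\eps}
\end{equation*}
for all compact open subgroups $H$ of $G$ and all irreducible smooth representations $\sigma$ of $H$.
\item There are compact open subgroups $H_r$ with $\vol(H_r)\to0$ for which $\vol(H_r)^{\theta(\pi)}\dim\pi^{H_r}$ tends to a positive limit.
\end{enumerate}
\end{theorem}

The proof occupies Sections~\ref{sec:orbits}--\ref{sec:groups}. Replacing $\mathbb{G}$ by its Weil restriction to $\Q_p$ changes neither $G$ nor the numbers $\theta(\cO)$, so in those sections we take $F=\Q_p$. We write $D=\dim\g$ and fix an embedding of fields $\Q_p\to\C$, by means of which varieties over $\Q_p$ give complex varieties. The letters $c$ and $C$ denote positive constants which may change from line to line.

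\section{Nilpotent orbits}\label{sec:orbits}

Fix a non-zero nilpotent orbit $\cO$ and put $\theta=\theta(\cO)$. Let $\OO$ be the orbit of the algebraic group $\mathbb{G}$ which contains $\cO$. This is a smooth, geometrically irreducible variety over $\Q_p$ of even dimension $2d>0$. It is stable under scalar multiplication, and its boundary has codimension at least $2$ in its closure. The $d$-th power of the Kirillov--Kostant form is a nowhere vanishing invariant volume form $\omega$ on $\OO$, and multiplication by a scalar $t$ multiplies $\omega$ by $t^d$. We write $\mu$ for the measure $|\omega|$ on $\OO(\Q_p)$, and $\mu_\C$ for the measure $|\omega|^2$ on $\OO(\C)$. The orbit $\cO$ is open in $\OO(\Q_p)$, and we may take $\mu_\cO$ to be the restriction of $\mu$.

Over $\C$, the orbit $\OO$ is a product of orbits $\OO_j$, of dimension $2d_j$ say, in the simple ideals $\g_{\C,j}$ of $\g_\C$. The Galois group permutes transitively the geometric simple factors of each $\g_i$ and fixes the points of $\cO$. Consequently
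\begin{equation}\label{eq:theta}
\theta=\max_j\frac{d_j}{\dim\g_{\C,j}}.
\end{equation}

Let $\PP(\OO)$ be the image of $\OO$ in the projective space $\PP(\g)$. By \cite{hir} we can choose a smooth projective variety $S$ over $\Q_p$ with a birational morphism onto the closure of $\PP(\OO)$ which is an isomorphism over $\PP(\OO)$. Let $\cL$ be the pull-back to $S$ of the hyperplane bundle and let $\Omega_S$ be the canonical bundle.

A local generator of $\cL^{-1}$ is a nowhere vanishing $\g$-valued function $y\mapsto X(y)$ on an open subset of $S$. Over $\PP(\OO)$ the map $(t,y)\mapsto tX(y)$ gives coordinates on $\OO$, in which
\begin{equation}\label{eq:eta}
\omega=t^{d-1}\,dt\wedge\eta
\end{equation}
for a nowhere vanishing form $\eta$ of top degree in $y$. Replacing $X$ by $fX$ replaces $\eta$ by $f^d\eta$. The forms $\eta$ therefore define a rational section $\xi$ of $\Omega_S\otimes\cL^d$.

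Choose a maximal compact subgroup $U$ of $\mathbb{G}(\C)$ and a $U$-invariant Hermitian inner product $(\ ,\ )$ on $\g_\C$, with norm $\|\ \|$. The centre and the simple ideals are mutually orthogonal. For $A\in\GL(\g_\C)$ define
\begin{equation*}
J(A)=\int_{S(\C)}\frac{|\eta|^2}{\|AX\|^{2d}}.
\end{equation*}
The integrand does not depend on the choice of $X$. Integrating (\ref{eq:eta}) with respect to $t$ shows that
\begin{equation}\label{eq:J}
J(A)=c\,\mu_\C(\{X\in\OO(\C):\|AX\|\leq1\})
\end{equation}
with $c$ independent of $A$.

\begin{lemma}\label{lem:section}
The section $\xi$ is regular on $S$ and spans $H^0(S,\Omega_S\otimes\cL^d)$.
\end{lemma}
\begin{proof}
Both statements may be checked over $\C$. By (\ref{eq:J}) and the theorem of \cite{rao}, applied to $\mathbb{G}(\C)$, the integral $J(1)$ is finite. Hence the rational forms $\eta$ are locally square integrable on $S(\C)$, and so they have no poles.

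Any other regular section restricts on $\PP(\OO)$ to $f\xi$ for a regular function $f$. The complement of $\PP(\OO)$ in the normalisation of its closure is empty or has codimension at least $2$. Thus $f$ extends to this normal projective variety and must be constant.
\end{proof}

\section{Volumes of ellipsoids}\label{sec:complex}

We now estimate $J(A)$, using the following case of \cite[Theorem 1.2]{be1}. Let $\mathscr{M}$ be a line bundle on a smooth complex projective variety $S$, and suppose that its pull-back to $\C\times S$ has a smooth Hermitian metric of semipositive curvature. Then the trivial bundle over $\C$ with fibre $H^0(S,\Omega_S\otimes\mathscr{M})$, equipped with the resulting $L^2$-norms $\|\ \|_\tau$ for $\tau\in\C$, has semipositive curvature. When the fibre is spanned by a single section $\xi$, this says that $\tau\mapsto-\log\|\xi\|_\tau^2$ is subharmonic.

\begin{lemma}\label{lem:concave}
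For $A\in\GL(\g_\C)$ and a Hermitian operator $T$ on $\g_\C$, the function $t\mapsto\log J(e^{-tT}A)$ is concave on the real line.
\end{lemma}
\begin{proof}
The map $(\tau,y)\mapsto e^{-\tau T}AX(y)$ is holomorphic and nowhere zero, so $d\log\|e^{-\tau T}AX(y)\|^2$ is smooth and plurisubharmonic. These functions are the local weights of a semipositive metric on the pull-back of $\cL^d$ to $\C\times S$, for which $\|\xi\|_\tau^2=J(e^{-\tau T}A)$. By Lemma~\ref{lem:section} and Berndtsson's theorem, $-\log J(e^{-\tau T}A)$ is subharmonic in $\tau$. It depends only on the real part of $\tau$, and is therefore convex in that variable.
\end{proof}

Call an invertible operator a \emph{contraction} if its operator norm is at most $1$. Every contraction has the form $ue^{-T}$, where $u$ is unitary and $T$ is Hermitian and positive semidefinite. Moreover $J(uA)=J(A)$ for all $A$.

\begin{proposition}\label{prop:round}
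If $A$ is a contraction, then $J(A)\leq|\det A|^{-2\theta}J(1)$.
\end{proposition}
\begin{proof}
For a Hermitian operator $T$, differentiating under the integral over the compact manifold $S(\C)$ gives
\begin{equation}\label{eq:derivative}
\frac{d}{dt}\Big|_{t=0}\log J(e^{-tT})
=\frac{2d}{J(1)}\int_{S(\C)}\frac{(TX,X)}{\|X\|^2}\,\frac{|\eta|^2}{\|X\|^{2d}}
=\tr(TM).
\end{equation}
Here $M$ is $2d$ times the average of the orthogonal projections onto the lines $\C X$, taken with respect to a $U$-invariant probability measure on $\PP(\OO)(\C)$. Thus $M$ commutes with $U$ and vanishes on the centre of $\g_\C$. The ideals $\g_{\C,j}$ are inequivalent non-trivial irreducible representations of $U$, so $M$ acts on $\g_{\C,j}$ by a scalar $m_j$.

To find $m_j$, let $E_j$ be the orthogonal projection onto $\g_{\C,j}$. The operator $e^{-tE_j}$ preserves $\OO$ and multiplies $\omega$ by $e^{-td_j}$. By (\ref{eq:J}) we have $J(e^{-tE_j})=e^{2td_j}J(1)$, and then (\ref{eq:derivative}) gives $m_j\dim\g_{\C,j}=2d_j$. Hence $m_j\leq2\theta$ by (\ref{eq:theta}).

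Now write $A=ue^{-T}$ with $T$ positive semidefinite. A concave function lies below its tangents, so Lemma~\ref{lem:concave} gives
\begin{equation*}
\log J(A)\leq\log J(1)+\tr(TM)\leq\log J(1)+2\theta\tr T.
\end{equation*}
Since $|\det A|=e^{-\tr T}$, this is the required inequality.
\end{proof}

To handle non-trivial representations $\sigma$ we also need to enlarge an ellipsoid which is not round. The exponent is then weaker.

\begin{proposition}\label{prop:slope}
If $A\in\GL(\g_\C)$ and $A'$ is a contraction, then
\begin{equation*}
J(A'A)\leq|\det A'|^{-2}J(A).
\end{equation*}
\end{proposition}
\begin{proof}
Up to a unitary factor, $A'$ is a product of operators $e^{-bE}$, where $b\geq0$ and $E$ is an orthogonal projection of rank one. It therefore suffices to show that the concave function $\phi(t)=\log J(e^{-tE}A)$ has derivative at most $2$ everywhere. There is a linear form $\ell$ on $\g_\C$ with
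\begin{equation*}
\|e^{-tE}AX\|^2=\|(1-E)AX\|^2+e^{-2t}|\ell(X)|^2.
\end{equation*}
If $\ell$ vanishes on $\OO$, then $\phi$ is constant. Otherwise $\ell$ cuts out a non-empty subvariety of codimension one in the closure of $\OO$, and this meets $\OO$ because the boundary has codimension at least $2$. Choose a smooth point $X_0$ of the reduced hypersurface $\{\ell=0\}$ in $\OO(\C)$, scaled so that $\|AX_0\|<1/2$.

Near $X_0$ there are coordinates $z_1,\ldots,z_{2d}$ on $\OO(\C)$ for which $|\ell|\leq C|z_1|$. For $t\leq0$, the ellipsoid $\|e^{-tE}AX\|\leq1$ thus contains all points of a fixed neighbourhood of $X_0$ with $|z_1|\leq ce^t$. By (\ref{eq:J}) we obtain $\phi(t)\geq2t-C$ for all $t\leq0$. If $\phi'(t_0)>2$ for some $t_0$, then the bound $\phi(t)\leq\phi(t_0)+\phi'(t_0)(t-t_0)$ would contradict this as $t\to-\infty$.
\end{proof}

\section{Volumes of lattices}\label{sec:lattices}

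The passage from $\C$ to $\Q_p$ rests on the following standard observation.

\begin{lemma}\label{lem:transfer}
Let $W$ be a smooth, geometrically irreducible variety over $\Q_p$. Let $\alpha$ be a regular form of top degree on $W$, and let $f_1,\ldots,f_k$ be regular functions, not all zero. If $|\alpha|^2/\max_i|f_i|^2$ is locally integrable on $W(\C)$, then $|\alpha|/\max_i|f_i|$ is locally integrable on $W(\Q_p)$.
\end{lemma}
\begin{proof}
By \cite{hir} there is a proper birational morphism $\beta:W'\to W$ over $\Q_p$, with $W'$ smooth, such that the functions $f_i\circ\beta$ generate an invertible ideal. Let $f$ be a local generator of this ideal. Over either field, $\max_i|f_i\circ\beta|$ is locally bounded above and below by constant multiples of $|f|$. The hypothesis says that the rational form $\beta^*\alpha/f$ is locally square integrable over $\C$, so it is regular. Its absolute value is then locally integrable on $W'(\Q_p)$. The result follows because $\beta$ is proper on $\Q_p$-points and is an isomorphism away from sets of measure zero.
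\end{proof}

Fix a lattice $L_0$ in $\g$, and now let $\|\ \|$ be the $p$-adic norm on $\g$ with unit ball $L_0$. For $A\in\GL(\g)$ define
\begin{equation*}
J_p(A)=\int_{S(\Q_p)}\frac{|\eta|}{\|AX\|^d}.
\end{equation*}
Integrating (\ref{eq:eta}) with respect to $t$, as before, gives $J_p(A)=c\,\mu(A^{-1}L_0)$.

\begin{proposition}\label{prop:lattice}
For each $\eps>0$ there is a constant $C$ such that
\begin{equation*}
\mu(L')\leq C\,[L:L_0]^{\theta+\eps}\,[L':L]^{1+\eps}
\end{equation*}
for all lattices $L_0\subseteq L\subseteq L'$.
\end{proposition}
\begin{proof}
Choose a positive integer $m$ such that $m\theta$ is an integer and $D/m\leq\eps$. Propositions~\ref{prop:round} and~\ref{prop:slope} show that
\begin{equation*}
|\det A|^{2m\theta}\,|\det A'|^{2m}\,J(A'A)^m\leq J(1)^m
\end{equation*}
for all complex contractions $A$ and $A'$. By homogeneity, the left side is bounded as $A$ and $A'$ range over the invertible elements of any bounded subset of $\End(\g_\C)$. It follows that the density
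\begin{equation*}
|\det A|^{2m\theta}\,|\det A'|^{2m}\,|dA|^2\,|dA'|^2\prod_{j=1}^m\frac{|\eta(y_j)|^2}{\|A'AX(y_j)\|^{2d}}
\end{equation*}
is locally integrable on the complex points of $\End(\g)\times\End(\g)\times S^m$.

Cover $S$ by Zariski open sets on which $\cL$ is trivial. On the corresponding open sets of the product, this density is comparable with one of the form in Lemma~\ref{lem:transfer}: the form $\alpha$ is regular by Lemma~\ref{lem:section}, and the $f_i$ are all the products which contain $d$ coordinates of $A'AX(y_j)$ for each $j$. The corresponding $p$-adic density is therefore integrable over the compact set $\End(L_0)\times\End(L_0)\times S(\Q_p)^m$. That is,
\begin{equation}\label{eq:moment}
\int_{\End(L_0)}\int_{\End(L_0)}|\det A|^{m\theta}\,|\det A'|^m\,J_p(A'A)^m\,dA'\,dA<\infty.
\end{equation}

Given $L$ and $L'$, choose $A,A'\in\GL(\g)$ with $AL=L_0$ and $A'AL'=L_0$. Both lie in $\End(L_0)$, and
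\begin{equation*}
|\det A|=[L:L_0]^{-1},\qquad|\det A'|=[L':L]^{-1},\qquad J_p(A'A)=c\,\mu(L').
\end{equation*}
The integrand of (\ref{eq:moment}) is constant on the set of pairs $(gA,\,g'A'g^{-1})$ with $g,g'\in\GL(L_0)$. Right multiplication by $A$ scales Haar measure on $\End(\g)$ by $|\det A|^D$, so this set has measure $c\,|\det A|^D|\det A'|^D$. Hence (\ref{eq:moment}) implies that
\begin{equation*}
\mu(L')^m\leq C\,[L:L_0]^{m\theta+D}\,[L':L]^{m+D},
\end{equation*}
with $C$ independent of $L$ and $L'$. Taking $m$-th roots completes the proof.
\end{proof}

\begin{corollary}\label{cor:coset}
For each $\eps>0$ there is a constant $C$ with the following property. If $L\supseteq L_0$ is a lattice and $Y\in\g$ has order $N$ in $\g/L$, then
\begin{equation*}
\mu_\cO(Y+L)\leq C\,[L:L_0]^{\theta+\eps}N^\eps.
\end{equation*}
\end{corollary}
\begin{proof}
Let $L'=L+\Z_pY$, so that $[L':L]=N$. Multiplication by $\Z_p^\times$ preserves $L$, $L'$ and $\mu$, and it carries $Y+L$ to at least $(1-p^{-1})N$ distinct cosets in $L'$. Therefore
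\begin{equation*}
\mu_\cO(Y+L)\leq\mu(Y+L)\leq\frac{2\mu(L')}{N},
\end{equation*}
and Proposition~\ref{prop:lattice} applies.
\end{proof}

The corollary also holds for the zero orbit, whose measure is a point mass.

\section{Compact open subgroups}\label{sec:groups}

We return to the representation $\pi$. Choose a lattice $\Lambda_0$ in $\g$ with $[\Lambda_0,\Lambda_0]\subseteq p^2\Lambda_0$. We take it so small that $\exp$ is a measure-preserving homeomorphism from $\Lambda_0$ onto a uniform pro-$p$ open subgroup $K_0$ of $G$, and that (\ref{eq:lce}) holds for functions supported in $\Lambda_0$. For a character $\chi$ of a compact open subgroup $H$, let $\pi^{H,\chi}$ denote the subspace on which $H$ acts by $\chi$.

Suppose that $\h\subseteq\Lambda_0$ is a lattice for which $\exp\h$ is a group, and that $\chi$ is a character of this group of the form $\chi(\exp X)=\psi(\langle Y,X\rangle)$. Take $f$ in (\ref{eq:lce}) to be $\vol(\exp\h)^{-1}\psi(-\langle Y,X\rangle)$ on $\h$ and zero elsewhere. Then $\pi(f\circ\log)$ is the projection onto $\pi^{\exp\h,\chi}$ and $\hat f$ is the characteristic function of $Y+\h^\perp$, so
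\begin{equation}\label{eq:fixed}
\dim\pi^{\exp\h,\chi}=\sum_\cO c_\cO\,\mu_\cO(Y+\h^\perp).
\end{equation}
Every pair $(H,\chi)$ has this form after passing to a subgroup of bounded index.

\begin{lemma}\label{lem:linear}
There is a constant $C$, depending only on $p$ and $D$, with the following property. For each open subgroup $H$ of $K_0$ and each smooth character $\chi$ of $H$, there are a lattice $\h\subseteq\Lambda_0$ and an element $Y\in\g$ such that
\begin{enumerate}[(i)]
\item $\exp\h$ is a subgroup of $H$ of index at most $C$;
\item $\chi(\exp X)=\psi(\langle Y,X\rangle)$ for all $X\in\h$; and
\item $[\h,\h]\subseteq\h$ and $\langle Y,[\h,\h]\rangle\subseteq\Z_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
The order of $\chi$ is a power $p^j$ of $p$. Consider
\begin{equation*}
\tilde H=\{(h,z)\in H\times p^{-j}\Z_p:\chi(h)=\psi(z)\}.
\end{equation*}
This group projects onto $H$, and it is open in the uniform group $K_0\times p^{-j}\Z_p$ of dimension $D+1$. Every closed subgroup of the latter is generated by at most $D+1$ elements \cite[Theorem 3.8]{ddms}. By \cite[Theorem 3.10]{ddms}, $\tilde H$ therefore has a powerful open subgroup $\tilde H'$ whose index is bounded in terms of $p$ and $D$. Being torsion-free, $\tilde H'$ is uniform \cite[Theorem 4.5]{ddms}.

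For $x,y\in\tilde H'$, the product $x^{p^n}y^{p^n}$ is a $p^n$-th power in $\tilde H'$ and the commutator $[x^{p^n},y^{p^n}]$ is a $p^{2n}$-th power in $\tilde H'$ \cite[Chapter 4]{ddms}. The formulae
\begin{equation*}
\log x+\log y=\lim_{n\to\infty}p^{-n}\log(x^{p^n}y^{p^n}),\qquad
[\log x,\log y]=\lim_{n\to\infty}p^{-2n}\log[x^{p^n},y^{p^n}]
\end{equation*}
then show that $\tilde\h=\log\tilde H'$ is a lattice in $\g\oplus\Q_p$ which is closed under the bracket.

Let $\h$ be the projection of $\tilde\h$ to $\g$. Then $\exp\h$ is the projection of $\tilde H'$ to $H$, which gives (i). If $(X,z)\in\tilde\h$ then $\chi(\exp X)=\psi(z)$. Hence $\chi\circ\exp$ is a smooth character of the additive group $\h$, which gives (ii). Finally, the bracket of $(X,z)$ and $(X',z')$ is $([X,X'],0)$, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Every compact subgroup of $G$ lies in a maximal compact subgroup, and these fall into finitely many conjugacy classes \cite[\S3.2]{tits}. Conjugating the pair $(H,\sigma)$ changes neither side of the inequality, so we may assume that $H_0=H\cap K_0$ has bounded index in $H$.

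Let $\sigma_0$ be an irreducible subrepresentation of the restriction of $\sigma$ to $H_0$. It factors through a finite $p$-group, so it is induced from a character $\chi$ of an open subgroup $H_1$ of $H_0$. Since $\sigma_0$ generates $\sigma$, Frobenius reciprocity gives
\begin{equation}\label{eq:monomial}
\dim\Hom_H(\sigma,\pi)\leq\dim\pi^{H_1,\chi},\qquad[K_0:H_1]\leq C\,\frac{\dim\sigma}{\vol(H)}.
\end{equation}
Apply Lemma~\ref{lem:linear} to $(H_1,\chi)$ and set $a=[\Lambda_0:\h]$. Then $a=[K_0:\exp\h]\leq C[K_0:H_1]$, so it is enough to bound the right side of (\ref{eq:fixed}) by $Ca^{\theta(\pi)+3\eps}$.

If $Y+\h^\perp$ contains no nilpotent element then that sum is zero. Otherwise we may replace $Y$ by a nilpotent element of the coset, which does not affect (ii) or (iii) of the lemma. In particular $Y\in[\g,\g]$. As $a\Lambda_0\subseteq\h$, property (iii) implies that $a^2Y$ lies in
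\begin{equation*}
\{Y'\in[\g,\g]:\langle Y',[\Lambda_0,\Lambda_0]\rangle\subseteq\Z_p\}.
\end{equation*}
This is a fixed compact set, because the form is non-degenerate on $[\g,\g]$. Hence the order of $Y$ in $\g/\h^\perp$ is at most $Ca^2$.

Now take $L_0=\Lambda_0^\perp$ and $L=\h^\perp$, so that $[L:L_0]=a$. For each of the finitely many orbits with $c_\cO\neq0$, Corollary~\ref{cor:coset} gives
\begin{equation*}
\mu_\cO(Y+\h^\perp)\leq Ca^{\theta(\cO)+\eps}a^{2\eps}\leq Ca^{\theta(\pi)+3\eps}.
\end{equation*}
Since $\eps$ was arbitrary, the result follows.
\end{proof}

For the second part we need the theorem of M\oe glin and Waldspurger \cite{mw}, extended to $p=2$ by Varma \cite{var}. It implies that $c_\cO>0$ whenever $\cO$ is maximal, under inclusion of closures, among the orbits with $c_\cO\neq0$. This is proved there for irreducible $\pi$. The case of finite length follows, since the coefficient of an orbit which is maximal among those occurring in any of the constituents is a sum of non-negative terms, not all zero.

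\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Choose a simple ideal $\g_i$ at which the maximum defining $\theta(\pi)$ is attained, and write $\g=\g_i\oplus\g'$ with $\g'$ the complementary ideal. Choose lattices $\fl\subseteq\g_i$ and $\fl'\subseteq\g'$ such that $\Lambda=\fl\oplus\fl'$ lies in $\Lambda_0$ and $[\Lambda,\Lambda]\subseteq p^2\Lambda$. For $r,k\geq0$ we have the open subgroup
\begin{equation*}
H_{r,k}=\exp(p^{2r}\fl\oplus p^{2k}\fl').
\end{equation*}
Let $2a(\cO)$ and $2b(\cO)$ be the dimensions of the projections of $\cO$ to $\g_i$ and $\g'$. By the Jacobson--Morozov theorem, $\cO$ is stable under multiplication of either component by a non-zero square. The homogeneity of $\omega$ and (\ref{eq:fixed}) therefore give
\begin{equation*}
\dim\pi^{H_{r,k}}=\sum_\cO c_\cO\,\mu_\cO(\Lambda^\perp)\,p^{2ra(\cO)+2kb(\cO)}.
\end{equation*}
Each $\mu_\cO(\Lambda^\perp)$ is positive because $0$ lies in the closure of $\cO$.

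Among the orbits with $c_\cO\neq0$, consider those for which $(a(\cO),b(\cO))$ is largest in the lexicographic order. They have $a(\cO)=\theta(\pi)\dim\g_i$. They are also maximal under inclusion of closures, so their coefficients are positive. Thus, if we fix $k$ sufficiently large, the sum is a polynomial in $p^{2r}$ of degree $\theta(\pi)\dim\g_i$ with positive leading coefficient. As $\vol(H_{r,k})=c\,p^{-2r\dim\g_i}$, we may take $H_r=H_{r,k}$.
\end{proof}

\begin{remark}
The restriction of a parabolically induced representation to a compact subgroup is unchanged when the inducing representation is twisted by an unramified character. A single constant $C$ therefore serves for all irreducible representations in a Bernstein component, provided that we use the exponent of the full induced representation. We have not shown that the constant can be chosen independently of the component, nor that $\eps$ can be omitted.
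\end{remark}

\section{Application to principal series representations}

Let $F$ again be any finite extension of $\Q_p$. For representations induced from characters, Theorem~\ref{thm:main} becomes a statement about double cosets and its constant is independent of the character.

\begin{corollary}\label{cor:flags}
Suppose that $[\g,\g]$ is simple. Let $P$ be a parabolic subgroup of $G$ and set $\theta_P=\dim(G/P)/\dim[\g,\g]$. For each $\eps>0$ there is a constant $C$ such that
\begin{equation*}
|P\backslash G/H|\leq C\vol(H)^{-\theta_P-\eps}
\end{equation*}
and
\begin{equation*}
\dim\Hom_H(\sigma,\Ind_P^G\nu)\leq C\left(\frac{\dim\sigma}{\vol(H)}\right)^{\theta_P+\eps}
\end{equation*}
for all compact open subgroups $H$, all irreducible smooth representations $\sigma$ of $H$ and all smooth characters $\nu$ of $P$. The exponent $\theta_P$ is optimal.
\end{corollary}
\begin{proof}
The representation $\pi=C^\infty(P\backslash G)$ has finite length and $\dim\pi^H=|P\backslash G/H|$. In the proof of Theorem~\ref{thm:main}(ii) we now have $\g'=\z$. The orbits of $H_r$ on the compact manifold $P\backslash G$ are therefore comparable with balls of radius $p^{-2r}$, and their number is comparable with $\vol(H_r)^{-\theta_P}$. Hence $\theta(\pi)=\theta_P$, which gives the first inequality and the optimality.

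For any character $\chi$ of a compact open subgroup $H_1$, a function in $(\Ind_P^G\nu)^{H_1,\chi}$ is determined by one value on each double coset. This space thus has dimension at most $|P\backslash G/H_1|$, and the second inequality follows from the first by (\ref{eq:monomial}).
\end{proof}

Let $\R$ be the ring of integers of $F$, let $K=\GL(n,\R)$ with $n\geq2$, and let $B$ be the subgroup of upper triangular matrices in $K$. Every unramified principal series representation $V$ of $\GL(n,F)$ restricts to $\Ind_B^K1$. Writing $\I$ for the intertwining number over $K$, we obtain the following.

\begin{corollary}\label{cor:gln}
For each $\eps>0$ there is a constant $C=C(n,F,\eps)$ such that
\begin{equation*}
\I(\Ind_H^K1,V)=|H\backslash K/B|\leq C\,[K:H]^{\frac{n}{2n+2}+\eps}
\end{equation*}
for every open subgroup $H$ of $K$, and
\begin{equation*}
\I(\rho,V)\leq C\,(\dim\rho)^{\frac{n}{2n+2}+\eps}
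\end{equation*}
for every irreducible smooth representation $\rho$ of $K$.
\end{corollary}

The first exponent is attained when $H$ is generated by the scalar matrices in $K$ and a principal congruence subgroup. The second is not optimal in general, since there the subgroup is fixed; it is smaller than the exponent $(n-2)/(n+2)$ of \cite{ggh} precisely when $n\geq5$.

By Theorem~\ref{thm:main}, both bounds also hold for an arbitrary irreducible representation $\pi$ of $\GL(n,F)$, with a constant depending on $\pi$. The exponent $n/(2n+2)$ may then be replaced by
\begin{equation*}
\theta(\pi)=\frac{n^2-\sum_i\lambda_i^2}{2(n^2-1)},
\end{equation*}
where $\lambda$ is the partition conjugate to the Jordan type of an orbit of largest dimension in (\ref{eq:lce}).

Our proof has used characteristic zero in an essential way. For the principal series, however, a direct argument gives the exponent $1/2$ over every local field. By Corollary~\ref{cor:gln} and the comment after it, no smaller exponent is valid for all $n$ in characteristic zero, and the same subgroups show this in positive characteristic.

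\begin{proposition}
Let $F$ be a non-archimedean local field of any characteristic and let $\mathbb{G}$ be a split reductive group over $\R$ with Borel subgroup $\mathbb{B}$. Put $K=\mathbb{G}(\R)$ and $B=\mathbb{B}(\R)$. For each $\eps>0$ there is a constant $C$ such that $|H\backslash K/B|\leq C[K:H]^{1/2+\eps}$ for every open subgroup $H$ of $K$.
\end{proposition}
\begin{proof}
Give $K/B$ its invariant probability measure and set $N=[K:H]$. For $x,y\in K/B$, let $v(x)$ be the measure of the orbit $Hx$, and let $w(x,y)$ be the measure of the diagonal orbit $K(x,y)$ in $K/B\times K/B$. Since $H(x,y)\subseteq Hx\times Hy$, we have
\begin{equation}\label{eq:pairs}
v(x)v(y)\geq w(x,y)/N.
\end{equation}

Let $\mathbb{U}$ be the unipotent radical of $\mathbb{B}$ and identify the open Bruhat cell with $\mathbb{U}(F)$, with Haar measure $du$ giving $\mathbb{U}(\R)$ volume $1$. On this cell the invariant measure is $\delta(u)\,du$ for a positive left $\mathbb{U}(\R)$-invariant function $\delta$. The Gindikin--Karpelevich formula shows that $\int\delta(u)^b\,du$ converges for $b>1/2$ (see \cite[\S3]{cas}). If $x$ is the base point and $y$ corresponds to $u$, then $w(x,y)$ is the measure of $By$, which is at least $\delta(u)$. Hence for each $0<s<1/2$ the integral $\int w(x,y)^{-s}\,dy$ is a finite constant, independent of $x$ by invariance.

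Suppose that $\Sigma=\{x:t\leq v(x)<2t\}$ is non-empty. Its measure $m$ is then at least $1/N$. Given $x\in\Sigma$, the convergence of the integral provides $y\in\Sigma$ with $w(x,y)\geq c\,m^{1/s}$, so $t^2\geq c\,m^{1/s}/N$ by (\ref{eq:pairs}). The number of $H$-orbits in $\Sigma$ is therefore at most
\begin{equation*}
m/t\leq CN^{1/2}m^{1-1/(2s)}\leq CN^{1/(2s)-1/2}.
\end{equation*}
As $1/N\leq v\leq1$, at most $1+\log_2N$ such sets cover $K/B$. The result follows on taking $s$ close to $1/2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{aa} A.~Aizenbud and N.~Avni, \emph{Representation growth and rational singularities of the moduli space of local systems}, Invent. Math. \textbf{204} (2016), 245--316.

\bibitem{be1} B.~Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. (2) \textbf{169} (2009), 531--560.

\bibitem{be2} B.~Berndtsson, \emph{A Brunn--Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry}, Invent. Math. \textbf{200} (2015), 149--200.

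\bibitem{cn} P.~S.~Campbell and M.~Nevins, \emph{Branching rules for unramified principal series representations of $\GL(3)$ over a $p$-adic field}, J. Algebra \textbf{321} (2009), 2422--2444.

\bibitem{cas} W.~Casselman, \emph{The unramified principal series of $p$-adic groups. I. The spherical function}, Compositio Math. \textbf{40} (1980), 387--406.

\bibitem{ce} D.~Cordero-Erausquin, \emph{Santal\'o's inequality on $\C^n$ by complex interpolation}, C. R. Math. Acad. Sci. Paris \textbf{334} (2002), 767--772.

\bibitem{ddms} J.~D.~Dixon, M.~P.~F.~du Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem{fl} T.~Finis and E.~Lapid, \emph{An approximation principle for congruence subgroups}, J. Eur. Math. Soc. \textbf{20} (2018), 1075--1138.

\bibitem{ggh} I.~Glazer, J.~Gordon and Y.~I.~Hendel, \emph{Integrability and singularities of Harish-Chandra characters}, arXiv:2312.01591.

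\bibitem{hc} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, with notes by S.~DeBacker and P.~J.~Sally, Jr., University Lecture Series 16, Amer. Math. Soc., 1999.

\bibitem{hir} H.~Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero. I, II}, Ann. of Math. (2) \textbf{79} (1964), 109--326.

\bibitem{howe} R.~Howe, \emph{The Fourier transform and germs of characters (case of $\GL_n$ over a $p$-adic field)}, Math. Ann. \textbf{208} (1974), 305--322.

\bibitem{kk} S.~Kionke and B.~Klopsch, \emph{Zeta functions associated to admissible representations of compact $p$-adic Lie groups}, arXiv:1707.08485.

\bibitem{ms} S.~Marshall and S.~W.~Shin, \emph{Endoscopy and cohomology in a tower of congruence manifolds for $U(n,1)$}, Forum Math. Sigma \textbf{7} (2019).

\bibitem{mw} C.~M\oe glin and J.-L.~Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. \textbf{196} (1987), 427--452.

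\bibitem{opv} U.~Onn, A.~Prasad and L.~Vaserstein, \emph{A note on Bruhat decomposition of $\GL(n)$ over local principal ideal rings}, Comm. Algebra \textbf{34} (2006), 4119--4130.

\bibitem{os} U.~Onn and P.~Singla, \emph{On the unramified principal series of $\GL(3)$ over non-archimedean local fields}, J. Algebra \textbf{397} (2014), 1--17.

\bibitem{rao} R.~Ranga Rao, \emph{Orbital integrals in reductive groups}, Ann. of Math. (2) \textbf{96} (1972), 505--510.

\bibitem{tits} J.~Tits, \emph{Reductive groups over local fields}, Proc. Sympos. Pure Math. 33, Part 1, Amer. Math. Soc., 1979, 29--69.

\bibitem{var} S.~Varma, \emph{On a result of Moeglin and Waldspurger in residual characteristic $2$}, Math. Z. \textbf{277} (2014), 1027--1048.

\end{thebibliography}

\end{document}
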